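\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[colorlinks=false]{hyperref}
\calclayout

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\holo}{\mathcal{O}}
\newcommand{\can}{\mathcal{K}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\adj}{adj}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[The Oka principle for Legendrian immersions]{The Oka principle for Legendrian immersions of Stein manifolds via complete deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Near a Stein compact, every infinitesimal deformation of a holomorphic Legendrian immersion into $\C^{2n+1}$ is shown to be a finite sum of complete ones. From this we derive the holomorphic counterpart of the Gromov--Lees existence theorem, with Runge approximation. An $n$-dimensional Stein manifold $X$ has an injective holomorphic Legendrian immersion into $\C^{2n+1}$ if and only if the symplectic bundle $TX\oplus T^*X$ is topologically trivial. This always holds for $n\le3$.
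\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

According to the Oka principle, an analytic problem on a Stein manifold should be solvable as soon as its topological version is. For conditions on derivatives, the model results are the theorem of Yakov Eliashberg and Mikhael Gromov on immersions \cite{EG} and that of Franc Forstneri\v c on submersions \cite{F03}. Both concern open conditions. A basic closed condition is that of being Lagrangian, or Legendrian. In the smooth category its h-principle is the classical theorem of Gromov and Alexander Lees \cite{PDR, Lees}.

\smallskip
The holomorphic theory has so far been a theory of curves. Antonio Alarc\'on, Forstneri\v c and Francisco L\'opez \cite{AFL} embedded every open Riemann surface as a Legendrian curve in $\C^3$, and Forstneri\v c and Finnur L\'arusson \cite{FL} proved the corresponding Oka principle. On a curve the Legendrian equation is solved by integration, and the difficulty lies in the periods. In dimension $n\ge2$ one meets a nonlinear system of $n(n-1)/2$ partial differential equations. To our knowledge, no criterion for its solvability on a given Stein manifold was known, and no Runge theorem, even on convex sets. This paper supplies both, in every dimension.

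\medskip
Let $(x,y,z)$ be coordinates on $\C^n\times\C^n\times\C$, and put
\[
\alpha=dz-y\cdot dx,\qquad \omega=d\alpha=\sum_j dx_j\wedge dy_j .
\]
Throughout, $X$ is a Stein manifold of dimension $n\ge1$. The words ``near $K$'' mean ``on an open neighborhood of $K$''. A Stein compact is a compact set with a basis of Stein neighborhoods.

\begin{definition}
A \textbf{Legendrian immersion} of an open set $U\subset X$ is a holomorphic immersion $f\colon U\to\C^{2n+1}$ with $f^*\alpha=0$. A \textbf{regular homotopy} is a continuous path of Legendrian immersions of a fixed open set. An \textbf{infinitesimal deformation} of $f$ is a holomorphic solution of the linearization at $f$ of the equation $f^*\alpha=0$.
\end{definition}

In Section \ref{sec: shears} we introduce \emph{shears}. They are one-parameter deformations of Legendrian immersions, defined for all complex times, which depend on an arbitrary section of a line bundle over the source. Their initial velocities are called \emph{shear fields}. The first result is a density property for the space of Legendrian immersions.

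\begin{introtheorem}\label{thm: span}
Let $f$ be a Legendrian immersion near a Stein compact $K\subset X$. Every infinitesimal deformation of $f$ is, near $K$, a finite sum of shear fields.
\end{introtheorem}

The idea comes from the proof by Gaofeng Huang and Frank Kutzschebauch of the symplectic density property of cotangent bundles \cite[\S\S2--3]{HK}, which builds on the method of Shulim Kaliman and Kutzschebauch \cite{KK}. There one starts from fields that are complete because they are linear along the cotangent fibers. The Leibniz rule yields a module over the ring of functions inside the Lie algebra they generate. A linear group shows that this module fills each fiber, and Cartan's Theorem B makes the result global. We run these steps on a space of maps, with functions on the \emph{source} as coefficients. No injectivity of $f$, and no convexity of its image, is then needed.

As in the theory of Erik Anders\'en and L\'aszl\'o Lempert \cite{AL}, such a statement leads to the approximation of isotopies.

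\begin{introtheorem}\label{thm: runge}
Let $f$ be a Legendrian immersion of $X$, let $K\subset X$ be compact and $\holo(X)$-convex, and let $f_t$, $t\in[0,1]$, be a regular homotopy near $K$ with $f_0=f$. For every $\epsilon>0$ there is a regular homotopy $F_t$ on $X$ with $F_0=f$ and $|F_t-f_t|<\epsilon$ on $K$ for all $t$.
\end{introtheorem}

We now come to the main result.

\begin{definition}
A \textbf{formal Legendrian immersion} is a continuous map $\Theta\colon TX\to\C^{2n}$ which sends every tangent space $\C$-linearly and isomorphically onto an $\omega$-Lagrangian subspace. A Legendrian immersion $f$ determines the formal one $\theta_f=d(x\circ f,\,y\circ f)$.
\end{definition}

\begin{introtheorem}\label{thm: oka}
Every formal Legendrian immersion $\Theta$ of a Stein manifold $X$ is homotopic to $\theta_F$ for an injective Legendrian immersion $F\colon X\to\C^{2n+1}$.

If $\Theta=\theta_f$ near an $\holo(X)$-convex compact set $K$, for a Legendrian immersion $f$ near $K$, then $F$ can be chosen arbitrarily close to $f$ on $K$.
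\end{introtheorem}

The complex structure of $X$ is fixed here, in contrast to the soft Oka principle of Forstneri\v c and Marko Slapar \cite{FS}. The existence problem is thus reduced to topology.

\begin{introtheorem}\label{thm: existence}
For an $n$-dimensional Stein manifold $X$ the following are equivalent.
\begin{enumerate}
\item $X$ has an injective Legendrian immersion into $\C^{2n+1}$.
\item $X$ has a holomorphic Lagrangian immersion into $(\C^{2n},\omega)$.
\item The complex symplectic bundle $TX\oplus T^*X$ is topologically trivial.
\end{enumerate}
They hold whenever $n\le3$, and whenever $TX$ is trivial. For $n=4$ they hold exactly when $c_1(X)^2=2c_2(X)$ in $H^4(X,\mathbb Z)$.
\end{introtheorem}

If $X$ immerses into $\C^n$, then (1) is obtained from $1$-jets of functions. This requires $TX$ to be trivial. The converse question of Eliashberg and Gromov, whether triviality of $TX$ yields such an immersion, plays no role below. For curves, \cite{AFL} and \cite{FL} also give properness and a parametric statement; we prove neither in higher dimension.

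\smallskip
Some further ideas are borrowed. Modifying a map only to high order along a degeneracy locus is the device of \cite{EG}. Composing complete deformations is Gromov's method of sprays \cite{G89}. Inverting a linearized equation by differential operators and then applying Newton's method goes back to Nash; see \cite[\S2.3]{PDR}. The induction over an exhaustion follows \cite{HL, F03}.

\medskip
Section \ref{sec: shears} constructs the shears, and Section \ref{sec: span} proves Theorem \ref{thm: span}. Approximation is treated in Section \ref{sec: runge} and the Oka principle in Section \ref{sec: oka}. Theorem \ref{thm: existence} and examples are in Section \ref{sec: examples}.

\section{Complete Deformations of Legendrian Immersions}\label{sec: shears}

\subsection{Shears}
A \textbf{Darboux system} is a polynomial automorphism $\Psi$ of $\C^{2n+1}$ with $\Psi^*\alpha=\alpha$. We regard it as a new system of coordinates. Every polynomial automorphism $\psi$ of $(\C^{2n},\omega)$ lifts to the Darboux system $(\psi,z+P)$, where $dP=\psi^*(y\cdot dx)-y\cdot dx$.

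The lifts of affine symplectic maps form a connected Lie group $\mathcal A$. Call a linear isomorphism from $\C^n$ onto a Lagrangian subspace of $\C^{2n}$ a \emph{Lagrangian frame}. By Witt's theorem, $\mathcal A$ acts transitively on pairs consisting of a point of $\C^{2n+1}$ and a Lagrangian frame. In particular the manifold of Lagrangian frames is connected.

Let $f$ be a Legendrian immersion of $U$ and write $\Psi\circ f=(x,y,z)$. Its \emph{Jacobian} in this system is
\[
J=dx_1\wedge\dots\wedge dx_n ,
\]
a section of the canonical bundle $\can$. For $s\in\Gamma(U,\can^{-4})$ put $u=\langle s,J^4\rangle\in\holo(U)$. In local coordinates $\zeta$ on $U$, we regard $s$ and $J=\det(\partial x/\partial\zeta)$ as functions and differentials as row vectors. Then
\begin{equation}\label{eta}
\eta=J^2\,(J\,ds+4s\,dJ)\,\adj(\partial x/\partial\zeta)
\end{equation}
solves $du=\eta\cdot dx$. The solution is unique where $J\neq0$, and \eqref{eta} vanishes where $J=0$. So $\eta\colon U\to\C^n$ is a well-defined holomorphic map.

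\begin{definition}
The \textbf{shear} of $f$ with parameter $s$ in the system $\Psi$ is
\[
S_{\Psi,s}(f)=\Psi^{-1}\circ(x,\;y+\eta,\;z+u).
\]
The \textbf{shear field} $V_\Psi(s)$ is the derivative of $S_{\Psi,ts}(f)$ at $t=0$.
\end{definition}

\begin{lemma}\label{lem: shear}
For every $s$, the map $S_{\Psi,s}(f)$ is a Legendrian immersion of $U$, regularly homotopic to $f$. It depends continuously on $(s,f)$ in the compact-open topology on $U$.
\end{lemma}
\begin{proof}
We have $d(z+u)-(y+\eta)\cdot dx=0$. Where $J\ne0$, the unchanged component $x$ is already an immersion. Where $J=0$, both $u$ and $\eta$ vanish to second order, so the $1$-jet of $f$ is unchanged. The homotopy is $t\mapsto S_{\Psi,ts}(f)$. Continuity holds because $S_{\Psi,s}(f)$ is locally a polynomial in finitely many derivatives of $f$ and $s$.
\end{proof}

No smallness of $s$ is required in Lemma \ref{lem: shear}. This will be used repeatedly.

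\subsection{Infinitesimal deformations}
View a map $v=(v_x,v_y,v_z)\colon U\to\C^{2n+1}$ as a vector field along $f$. Expanding gives
\begin{equation}\label{linearization}
(f+v)^*\alpha=Lv-v_y\cdot dv_x,\qquad Lv:=d(\alpha(v))+\omega(v,df\,\cdot).
\end{equation}
The infinitesimal deformations of $f$ are the solutions of $Lv=0$.

Assume that $U$ is Stein. The bundle map $f^*\ker\alpha\to T^*U$, $w\mapsto\omega(w,df\,\cdot)$, is onto, so it has a holomorphic right inverse $\nu$. Then
\begin{equation}\label{nu}
L(\nu e)=e\quad\text{for every holomorphic $1$-form } e .
\end{equation}

\begin{lemma}\label{lem: tangential}
If $Lv=0$ and $\alpha(v)=0$, then $v=df(\xi)$, where $\xi$ is the vector field determined by $e(\xi)=\omega(\nu e,v)$ for all $1$-forms $e$.
\end{lemma}
\begin{proof}
The vector $v$ lies in $\ker\alpha$ and is $\omega$-orthogonal to the Lagrangian subspace $df(TU)$ of $\ker\alpha$. Hence it belongs to that subspace. The formula for $\xi$ is the definition of $\nu$.
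\end{proof}

On the set $\{J\ne0\}$ and for any holomorphic function $u$, let $D_\Psi u$ be the vector field along $f$ with components $(0,\partial u/\partial x,u)$ in the system $\Psi$. Then
\begin{equation}\label{D}
L(D_\Psi u)=0,\qquad \alpha(D_\Psi u)=u,\qquad V_\Psi(s)=D_\Psi\langle s,J^4\rangle .
\end{equation}
By Lemma \ref{lem: tangential}, the difference of two such operators is tangent to $f$. We compute it in one case.

\begin{lemma}\label{lem: difference}
Let $\Psi=(x,y,z)$ be a Darboux system and $g$ a polynomial in one variable. Let $\Psi'$ be the system obtained by replacing $x_1$ with $x_1-g(y_1)$ and $z$ with $z-\int_0^{y_1}tg'(t)\,dt$. Write $\partial=\partial/\partial x_1$ in the local coordinates $x\circ f$ on $\{J\neq0\}$. Then $J'=(1-g'(y_1)\,\partial y_1)J$, and on $\{JJ'\ne0\}$ we have
\[
D_{\Psi'}u-D_\Psi u=df\big(b\,(\partial u)\,\partial\big),\qquad b=g'(y_1)\,J/J' .
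\]
\end{lemma}
\begin{proof}
The formula for $J'$ is immediate. Evaluating $du=\eta'\cdot dx'$ on $\partial$ gives $\eta_1'=(\partial u)J/J'$. Since $D_{\Psi'}u$ annihilates $x'$, its $x$-component is $(g'(y_1)\eta_1',0,\dots,0)$. The $x$-component of $D_\Psi u$ is zero. A vector tangent to $f$ is determined by its $x$-component where $J\neq0$.
\end{proof}

\section{Proof of the Density Property}\label{sec: span}

The operators $V_\Psi$ involve derivatives of $s$, so the span of their images is not obviously a module over $\holo(U)$. The first step is to find modules inside it.

\begin{lemma}\label{lem: module}
Let $f$ be a Legendrian immersion of a Stein open set $U$, let $p\in U$ and $0\neq e_1\in T_pU$. There are a holomorphic vector field $\xi$ on $U$ with $\xi(p)=e_1$, Darboux systems $\Psi_0,\Psi_1,\Psi_2$, and sections $s_0,s_1,s_2$ of $\can^{-4}$ such that
\begin{equation}\label{module}
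df(w\,\xi)=\sum_{i=0}^2V_{\Psi_i}(w\,s_i)
\end{equation}
for every holomorphic function $w$ on an open subset of $U$. With the same systems, \eqref{module} holds for every Legendrian immersion of $U$, with $\xi$ and $s_i$ depending continuously on it.
\end{lemma}
\begin{proof}
Extend $e_1$ to a basis of $T_pU$. Choose $\Psi_0\in\mathcal A$ so that $\Psi_0(f(p))=0$ and both $dx$ and $dy$ map this basis to the standard basis of $\C^n$. At $p$ we then have $\partial=e_1$, $y_1=0$ and $\partial y_1=1$.

Apply Lemma \ref{lem: difference} to $\Psi_0$ with $g(t)=-t$ and with $g(t)=t^2/2$. This gives systems $\Psi_1,\Psi_2$, with coefficients
\[
b_1=-J_0/J_1,\qquad b_2=y_1J_0/J_2 .
\]
Put $\varphi=b_2/b_1=-y_1J_1/J_2$. At $p$ we have $J_1=2J_0$ and $J_2=J_0\neq0$, hence $b_1\,\partial\varphi=1$. Write $D_i=D_{\Psi_i}$. By the Leibniz rule the derivatives of $u$ cancel in
\begin{equation}\label{leibniz}
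(D_1-D_0)(\varphi u)-(D_2-D_0)(u)=df\big(u\,b_1(\partial\varphi)\,\partial\big).
\end{equation}

It remains to clear denominators. By Theorem A there is a section $\sigma$ of $\can^{-15}$ such that $h=\langle\sigma,(J_0J_1J_2)^5\rangle$ equals $1$ at $p$. Put $\xi=h\,b_1(\partial\varphi)\,\partial$, and define $s_i$ by cancelling $J_i^4$ in
\[
\langle s_0,J_0^4\rangle=(1-\varphi)h,\qquad
\langle s_1,J_1^4\rangle=\varphi h,\qquad
\langle s_2,J_2^4\rangle=-h .
\]
Locally $\xi$ and the $s_i$ are polynomials in $\sigma$ and the derivatives of $f$, divisible by $J_0J_1J_2$. In particular they are holomorphic and depend continuously on $f$.

Equation \eqref{leibniz} with $u=wh$ gives \eqref{module} where $J_0J_1J_2\neq0$, and hence on every component of $U$ on which this product is not identically zero. On the other components both sides vanish.
\end{proof}

Next we pass from points to compact sets. The following form of Theorem \ref{thm: span} is the one needed later.

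\begin{proposition}\label{prop: inverse}
Let $f$ be a Legendrian immersion near a Stein compact $K$. There are Darboux systems $\Psi_1,\dots,\Psi_m$ and linear differential operators $R_1,\dots,R_m$, with holomorphic coefficients on a neighborhood of $K$, such that
\begin{equation}\label{inverse}
v=\sum_{i=1}^mV_{\Psi_i}(R_iv)+\nu(Lv)
\end{equation}
for every holomorphic vector field $v$ along $f$ on an open subset of this neighborhood.

The same systems serve for all Legendrian immersions sufficiently close to $f$ on a given neighborhood of $K$. The orders of the $R_i$, and the coefficients of the $R_i$ and of $\nu$ near $K$, are bounded uniformly for these immersions.
\end{proposition}
\begin{proof}
By \eqref{nu}, the field $v'=v-\nu(Lv)$ satisfies $Lv'=0$.

At each point some Darboux system has nonzero Jacobian. So finitely many systems have Jacobians $J_i$ without common zeros on a Stein neighborhood of $K$. By Theorem B there are sections $c_i$ with $\sum_i\langle c_i,J_i^4\rangle=1$. Put $u=\alpha(v')$ and
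\[
v''=v'-\sum_iV_{\Psi_i}(u\,c_i).
\]
Then $Lv''=0$ and $\alpha(v'')=0$. By Lemma \ref{lem: tangential}, $v''=df(\xi)$, where $\xi$ is obtained from $v$ by a linear differential operator.

By Lemma \ref{lem: module} and compactness, finitely many fields $\xi_j$ satisfying \eqref{module} span the tangent bundle on a Stein neighborhood of $K$. By Theorem B there are holomorphic $1$-forms $\lambda_j$ with $\sum_j\xi_j\otimes\lambda_j=\id$. Applying \eqref{module} to $\xi_j$ with $w=\lambda_j(\xi)$, and summing over $j$, proves \eqref{inverse}.

Now replace $f$ by a nearby immersion. Keep the systems, the sections $\sigma$ and $c_i$, the forms $\lambda_j$, and the $\C^{2n}$-component of $\nu$. Near $K$, the function $\sum\langle c_i,J_i^4\rangle$ is close to $1$, and the endomorphisms $\sum\xi_j\otimes\lambda_j$ and $e\mapsto\omega(\nu e,df\,\cdot)$ are close to the identity. Correcting $c_i$, $\lambda_j$ and $\nu$ by their inverses, and lifting $\nu$ to $\ker\alpha$, restores the three identities used above, with uniform bounds.
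\end{proof}

Taking $Lv=0$ in \eqref{inverse} proves Theorem \ref{thm: span}.

\section{Holomorphic Approximation of Regular Homotopies}\label{sec: runge}

Shears lose derivatives, so the usual passage from sums of fields to compositions of flows is not available. We use Newton's method instead. A finite composition of shears comes with a regular homotopy, obtained by switching on its parameters one after another. We call it the \emph{associated homotopy}.

\begin{lemma}\label{lem: newton}
Let $f_t$, $t\in[0,1]$, be a regular homotopy near a Stein compact $K_1$, and let $W\Subset\operatorname{int}K_1$ be open. For every $\epsilon>0$ there is $\delta>0$ with the following property.

Suppose that $F$ is a Legendrian immersion near $K_1$ with $|F-f_t|<\delta$ on $K_1$ for some $t$. Then finite compositions of shears, with parameters holomorphic on $W$, take $F$ arbitrarily close to $f_t$ uniformly on $W$. Their associated homotopies stay within $\epsilon$ of $f_t$ on $W$.
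\end{lemma}
\begin{proof}
Write $f=f_t$. By Proposition \ref{prop: inverse} and compactness of $[0,1]$, the constants below can be chosen independently of $t$. Put $v=F-f$, $s_i=-R_iv$, and
\[
F'=S_{\Psi_m,s_m}\circ\dots\circ S_{\Psi_1,s_1}(F).
\]
In each of finitely many charts, $F'-f$ is a polynomial in the derivatives of $v$ up to some order $k\geq1$, with bounded coefficients and no constant term. By \eqref{inverse}, its linear part is
\[
v-\sum_iV_{\Psi_i}(R_iv)=\nu(Lv).
\]
Since $F$ is Legendrian, \eqref{linearization} gives $Lv=v_y\cdot dv_x$. Thus $F'-f$ is a polynomial in the derivatives of $v$ all of whose terms have degree at least two.

Choose $r>0$ so that the $r$-neighborhood of $W$, for some Riemannian metric, lies in $K_1$. Iterate $F\mapsto F'$, and let $\epsilon_j$ be the supremum of $|F^{(j)}-f|$ on the $2^{-j}r$-neighborhood of $W$. By the Cauchy estimates there is $C\ge1$ with
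\[
\epsilon_{j+1}\le C\,4^{kj}\epsilon_j^2\qquad\text{as long as }\;C\,2^{kj}\epsilon_j\le1 .
\]
The numbers $a_j=C\,4^{k(j+1)}\epsilon_j$ then satisfy $a_{j+1}\le a_j^2$ whenever $a_j\le1$. If $\delta$ is so small that $a_0<1$, then $a_j\le a_0^{2^j}$, and $F^{(j)}\to f$ uniformly on $W$.

The same estimates show that the homotopy associated with step $j$ stays within a fixed multiple of $a_j$ of $f$ on $W$. This is less than $\epsilon$ if $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: runge}]
Choose an $\holo(X)$-convex compact neighborhood $K_1$ of $K$ in the domain of the $f_t$, and a Stein Runge open set $W$ with $K\subset W\Subset\operatorname{int}K_1$. Let $\delta<\epsilon/3$ be given by Lemma \ref{lem: newton} for $\epsilon/3$. Choose $0=t_0<\dots<t_N=1$ so that $|f_t-f_{t_i}|<\delta$ on $K_1$ for $t\in[t_{i-1},t_i]$.

We choose compositions of shears $\Sigma_N,\dots,\Sigma_1$ in this order. Lemma \ref{lem: newton} gives $\Sigma_N$ whose associated homotopy, starting from $f_{t_{N-1}}$, stays within $\epsilon/3$ of $f_{t_N}$ on $W$. By Lemma \ref{lem: shear}, it stays within $\epsilon/2$ of $f_{t_N}$ on $K$ for all starting points in a neighborhood $\mathcal U_{N-1}$ of $f_{t_{N-1}}$, in the compact-open topology on $W$.

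Next, Lemma \ref{lem: newton} gives $\Sigma_{N-1}$ taking $f_{t_{N-2}}$ into $\mathcal U_{N-1}$, with the analogous control of its homotopy. By continuity it does the same, with the bound $\epsilon/2$ on $K$, for a neighborhood $\mathcal U_{N-2}$ of $f_{t_{N-2}}$. Continue down to $\Sigma_1$. Each use of Lemma \ref{lem: newton} starts from an exact member $f_{t_{i-1}}$ of the given path, so the same set $W$ serves throughout.

Apply $\Sigma_1,\dots,\Sigma_N$ successively to $f$, running the homotopy of $\Sigma_i$ during $[t_{i-1},t_i]$. The resulting path is within $5\epsilon/6$ of $f_t$ on $K$. It involves finitely many sections of $\can^{-4}$ on $W$. Approximate them by sections on $X$, using the Oka--Weil theorem. By Lemma \ref{lem: shear}, the new path consists of Legendrian immersions of all of $X$ and satisfies the required estimate.
\end{proof}

Applying the theorem to a slightly larger compact set, we also get approximation near $K$, and hence of derivatives on $K$.

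\begin{lemma}\label{lem: injective}
Let $f$ be a Legendrian immersion near a Stein compact $K$. An arbitrarily small regular homotopy near $K$ makes $f$ injective on $K$.
\end{lemma}
\begin{proof}
For any function $u$ and vector field $\xi$, the field $u\,\partial_z-\nu(du)+df(\xi)$ is an infinitesimal deformation, by \eqref{nu}. Its value at a point is arbitrary and depends only on the $1$-jet of $u$ and the value of $\xi$ there. So infinitesimal deformations take arbitrary values at two distinct points.

There is a neighborhood $\Delta$ of the diagonal in $K\times K$ in which small perturbations of $f$ have no double points. By Theorem \ref{thm: span} and compactness, a finite composition of shears gives a holomorphic family $f_\tau$, $\tau\in\C^N$, with $f_0=f$, such that $\tau\mapsto f_\tau(p)-f_\tau(q)$ is a submersion at $\tau=0$ for all $(p,q)\in (K\times K)\setminus\Delta$. Since $2n<2n+1$, Sard's theorem shows that for almost all small $\tau$ the difference $f_\tau(p)-f_\tau(q)$ has no zero on this set.
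\end{proof}

\section{Proof of the Oka Principle}\label{sec: oka}

Theorem \ref{thm: runge} allows us to work up to regular homotopy. To extend an immersion over a small set, we first deform it until it is nearly standard on the overlap. The extension is then a linear problem.

\subsection{Gluing}
A \emph{Cartan pair} is a pair $(A,B)$ such that $A$, $B$, $A\cup B$ and $C=A\cap B$ are Stein compacts and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. We use Forstneri\v c's splitting theorem.

\begin{theorem}[{\cite[Theorem 4.1]{F03}}]\label{thm: splitting}
Let $(A,B)$ be a Cartan pair and $\widetilde C$ an open neighborhood of $C$. There are open neighborhoods $A',B',C'$ of $A,B,C$ with the following property. For every injective holomorphic $\gamma\colon\widetilde C\to X$ sufficiently close to the identity there are injective holomorphic maps $a\colon A'\to X$ and $b\colon B'\to X$ with $\gamma\circ a=b$ on $C'$. They tend uniformly to the identity as $\gamma$ does.
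\end{theorem}

A holomorphic chart $\phi$ defines the \emph{standard} Legendrian immersion $g=(\phi,0,0)$. Call a formal Legendrian immersion \emph{graphical} at a point of the chart if its $x$-component $P$ satisfies $\|P\circ d\phi^{-1}-\id\|<1$. Its $y$-component is then the composition of $P$ with an arbitrary symmetric matrix. Hence the graphical ones form a contractible set at each point.

\begin{lemma}\label{lem: gluing}
Let $(A,B)$ be a Cartan pair, $\phi$ a chart near $B$, and $g=(\phi,0,0)$. Let $f$ be a Legendrian immersion of a Stein neighborhood $U$ of $A$. Assume that $C$ is $\holo(U)$-convex and that $c_t$ is a regular homotopy near $C$ from $f$ to $g$.

Then there are a Legendrian immersion $F$ near $A\cup B$ and a regular homotopy $F_t$, $t\in[0,2]$, near $A$ from $f$ to $F$, such that:
\begin{enumerate}
\item over $C$, $\theta_{F_t}$ is as close as we wish to $\theta_{c_t}$ for $t\le1$, and is graphical for $t\ge1$;
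\item $\theta_F$ is graphical over $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an $\holo(U)$-convex compact neighborhood $C_1$ of $C$ in the domains of $c_t$ and $\phi$, and an open set $\widetilde C$ with $C\subset\widetilde C\Subset\operatorname{int}C_1$. Take $A',B',C'$ from Theorem \ref{thm: splitting}. Fix open neighborhoods $A''\Subset A'\cap U$ of $A$ and $B''\Subset B'$ of $B$, the latter relatively compact in the chart, with $A''\cap B''\subset C'$. Finally fix a Stein open set $\Omega$ with $A\cup B\subset\Omega\subset A''\cup B''$.

Theorem \ref{thm: runge}, applied on $U$, gives a regular homotopy $F_t$, $t\in[0,1]$, on $U$ which starts at $f$ and approximates $c_t$ on $C_1$. Let $x'$ be the $x$-component of $F_1$. Then $\gamma=\phi^{-1}\circ x'$ is injective and close to the identity on $\widetilde C$. Theorem \ref{thm: splitting} gives $a,b$ with $x'\circ a=\phi\circ b$ on $A''\cap B''$. So these two maps define a holomorphic map
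\[
\tilde x\colon A''\cup B''\to\C^n .
\]
It is $C^1$-close to $\phi$ on $B''$. In particular its Jacobian $J$ has no zeros there.

Write $F_1\circ a=(\tilde x,y',z')$ on $A''$. Let $\mathcal I\subset\holo_\Omega$ be the coherent ideal of germs $\langle s,J^4\rangle$. The sheaf $\holo/\mathcal I$ vanishes on $B''\cap\Omega$, so $z'$ defines a section of it on all of $\Omega$. By Theorem B this section lifts to some $\tilde z\in\holo(\Omega)$. On $A''\cap\Omega$ we have $\tilde z-z'=\langle s,J^4\rangle$ with $s$ holomorphic; take $s=0$ on components where $J\equiv0$. Define
\[
F=S_{\id,s}(F_1\circ a)\ \text{ on } A''\cap\Omega,\qquad
F=\Big(\tilde x,\frac{\partial\tilde z}{\partial\tilde x},\tilde z\Big)\ \text{ on } B''\cap\Omega .
\]
Both are Legendrian immersions. They agree on the overlap, because there $J\neq0$ and $y$ is determined by $x$ and $z$. Property (2) is clear.

Embed $X$ in a Euclidean space and retract the straight segment from $\id$ to $a$ holomorphically onto $X$. This gives a path of holomorphic maps $a_\tau\colon A''\to U$ which are $C^1$-close to the identity. For $t\in[1,2]$, let $F_t$ run first through the $F_1\circ a_\tau$ and then through the $S_{\id,\tau s}(F_1\circ a)$, $\tau\in[0,1]$. Over $C$ the $x$-component stays $C^1$-close to $\phi$, which gives (1).
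\end{proof}

\subsection{Regular homotopies on the overlaps}
The overlaps will be convex sets or real annuli.

\begin{lemma}\label{lem: convex}
Any two Legendrian immersions near a compact convex set $C\subset\C^n$ are regularly homotopic near $C$.
\end{lemma}
\begin{proof}
Assume $0\in C$. As $\mathcal A$ is connected, we may arrange that $f=(x,y,z)$ satisfies $f(0)=0$, $dx(0)=\id$ and $dy(0)=0$. Then $z=O(|\zeta|^3)$, because $dz=y\cdot dx$. On a convex neighborhood of $C$, the maps
\[
\zeta\mapsto\big(t^{-1}x(t\zeta),\,t^{-1}y(t\zeta),\,t^{-2}z(t\zeta)\big),\qquad 0<t\le1,
\]
are Legendrian immersions. They tend to $(\zeta,0,0)$ as $t\to0$.
\end{proof}

For annuli we pass through the smooth category. Let $N\subset\R^n$ be open. Call a smooth map $c\colon N\to\C^{2n+1}$ a \emph{solution} if $c^*\alpha=0$ and its $n$ partial derivatives are linearly independent over $\C$. Then $\theta_c$ is a field of Lagrangian frames. A real analytic solution extends to a Legendrian immersion near $N$ in $\C^n$.

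Let $\Lambda_c$ be the Hermitian orthogonal complement of the complex span of $\theta_c$. It is a field of Lagrangian subspaces of $\C^{2n}$. For a map $G=(x,y,z)$ and a map $v=(p,q)$ to $\C^n\times\C^n$, put
\[
G*v=(x+p,\;y+q,\;z+y\cdot p+\tfrac12\,p\cdot q).
\]

\begin{lemma}\label{lem: correction}
Let $c$ be a solution. Let $G$ be a smooth map and $\Lambda$ a smooth field of Lagrangian subspaces, with $(G,\Lambda)$ sufficiently $C^2$-close to $(c,\Lambda_c)$ on a compact set. Near this set there is a unique small section $v$ of $\Lambda$ for which $G*v$ is a solution.

The value of $v$ at a point is a real analytic function of the $1$-jet of $(G,\Lambda)$ at that point, and it vanishes where $G^*\alpha=0$. In particular $v$ is $C^1$-small.
\end{lemma}
\begin{proof}
A direct computation gives
\[
(G*v)^*\alpha=G^*\alpha+\omega(v,\theta_G\,\cdot)+\tfrac12\,\omega(v,dv).
\]
Write $v=\sum v_iE_i$ in a local frame of $\Lambda$. Since $\omega(E_i,E_j)=0$, the last term equals $\frac12\sum v_iv_j\,\omega(E_i,dE_j)$, which contains no derivatives of the $v_i$. So at each point $(G*v)^*\alpha=0$ is a system of $n$ quadratic equations for $v_1,\dots,v_n$.

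For $(G,\Lambda)=(c,\Lambda_c)$ it has the solution $v=0$, and its linear part is invertible by transversality. The implicit function theorem gives $v$ with the stated properties. As $G*v$ is $C^1$-close to $c$, its partial derivatives are independent.
\end{proof}

We also need Gromov's h-principle for open manifolds, see \cite[\S2.2.2]{PDR} and \cite[\S13.5]{EM}: \emph{if a differential relation over an open manifold is invariant under diffeomorphisms, locally integrable and microflexible, then the inclusion of its solutions into its formal solutions is a weak homotopy equivalence.}

\begin{lemma}\label{lem: annulus}
Let $1\le k\le n$, and let $C=\{\zeta\in\R^k:r_1\le|\zeta|\le r_2\}\subset\C^n$ with $0<r_1<r_2$. Let $f,g$ be Legendrian immersions near $C$, and let $\Theta_t$ be a homotopy of formal Legendrian immersions over $C$ from $\theta_f$ to $\theta_g$. Then there is a regular homotopy $c_t$ near $C$ from $f$ to $g$ such that $\theta_{c_t}|_C$ is homotopic to $\Theta_t$ with fixed ends.
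\end{lemma}
\begin{proof}
Let $N$ be a thin open neighborhood of $C$ in $\R^n$ which deformation retracts onto $C$. Consider the $1$-jets of maps $N\to\C^{2n+1}$ whose linear part has values in $\ker\alpha$ and projects to a Lagrangian frame. This relation is invariant under diffeomorphisms of $N$. Its solutions are the solutions defined above, and its formal solutions are, up to homotopy, the fields of Lagrangian frames.

Local integrability asks that a family of such jets, parametrized by a cube, be realized by germs of solutions, keeping a realization given near the boundary of the cube. Using $\mathcal A$, we may assume that all the jets equal that of $(\zeta,0,0)$ at $0$. The germs of solutions with this jet correspond to the pairs of smooth germs $x=\zeta+O(|\zeta|^2)$, $z=O(|\zeta|^3)$, since $y$ is determined by $dz=y\cdot dx$. These pairs form a nonempty convex set, so local integrability follows.

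Microflexibility asks that a deformation $c^\tau$ of a solution $c$, given near a compact subset, extend for a short time over a larger compact set, also in compact families. Take $G=c+\chi(c^\tau-c)$ with a cutoff function $\chi$, and apply Lemma \ref{lem: correction} with $\Lambda=\Lambda_c$. The correction is continuous in the parameters and vanishes wherever $G$ is already a solution. So this gives the required extension, including its relative form.

Gromov's theorem now gives a path $c_t'$ of smooth solutions on $N$ from $f$ to $g$, in the homotopy class of $\Theta_t$. On a compact neighborhood of $C$ in $N$, approximate $(c'_t,\Lambda_{c'_t})$ in $C^2$, uniformly in $t$, by a family $(G_t,\Lambda_t)$ which is real analytic in $(t,\zeta)$. Adding $(1-t)(f-G_0)+t(g-G_1)$ to $G_t$, we may assume that $G_0=f$ and $G_1=g$.

Lemma \ref{lem: correction} gives solutions $c_t=G_t*v_t$ which are $C^1$-close to $c'_t$, with $c_0=f$ and $c_1=g$. They are real analytic in $(t,\zeta)$, so they extend holomorphically to a common neighborhood of $C$ in $\C^n$.
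\end{proof}

\subsection{The induction}
Fix $\Theta$. A \emph{marking} of a Legendrian immersion $f$ near a compact set $A$ is a homotopy over $A$ from $\Theta$ to $\theta_f$, taken up to homotopy with fixed ends. Markings restrict to subsets and are transported along regular homotopies.

For compact sets $A\subset A^+$, write $A\prec A^+$ if every marked immersion near $A$ is regularly homotopic, together with its marking, to the restriction of a marked immersion near $A^+$. This relation is transitive.

All charts below are taken on Stein Runge open subsets of $X$, which is possible because every point has arbitrarily small neighborhoods of this kind. A compact set which is polynomially convex in such a chart is $\holo(X)$-convex.

\begin{lemma}\label{lem: noncritical}
Let $\tau$ be smooth and strongly plurisubharmonic on an open subset of $X$. If $\{\tau\le t_2\}$ is compact and $\tau$ has no critical values in $[t_1,t_2]$, then $\{\tau\le t_1\}\prec\{\tau\le t_2\}$.
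\end{lemma}
\begin{proof}
By the bumping lemma (see \cite{HL} and \cite[\S5.10]{F17}), the larger set is obtained from the smaller one in finitely many steps $A\mapsto A\cup B$. Here $(A,B)$ is a Cartan pair, and $B$ and $C=A\cap B$ are nonempty and convex in a chart. The charts come from a fixed finite cover by small convexifying coordinate neighborhoods, which we choose as above.

By Lemmas \ref{lem: convex} and \ref{lem: gluing}, every Legendrian immersion near $A$ is regularly homotopic to one that is defined near $A\cup B$. The marking extends because $A$ is a deformation retract of $A\cup B$.
\end{proof}

Let $\rho$ be a strongly plurisubharmonic Morse exhaustion of $X$ with at most one critical point on each level. After a small modification, $\rho$ has a quadratic normal form in a chart $\phi$ around each critical point \cite[\S6.2]{F03}. Suppose the critical value is $0$ and the index is $k\geq1$. Then $\rho=-|\zeta|^2$ on $\R^k\subset\C^n$ in this chart. Put $E=\{\zeta\in\R^k:|\zeta|^2\le c\}$.

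By \cite[Lemma 6.7]{F03}, for every small $c>0$ there are $t_0\in(0,c)$ and a smooth strongly plurisubharmonic function $\tau$ on $\{\rho<3c\}$, without critical values in $(0,3c)$, such that $\{\tau\le2c\}$ is compact and
\begin{equation}\label{tau}
\{\rho\le-c\}\cup E\subset\{\tau\le0\}\subset\{\rho\le-t_0\}\cup E,\qquad \{\rho\le c\}\subset\{\tau\le2c\}.
\end{equation}

\begin{proposition}\label{prop: extension}
If $t_1<t_2$ are regular values of $\rho$, then $\{\rho\le t_1\}\prec\{\rho\le t_2\}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem: noncritical} it suffices to cross one critical level. At a critical point of index $0$ a new ball appears, on which we take the standard immersion. Otherwise we show $\{\rho\le-c\}\prec\{\rho\le c\}$ in the notation above.

By Lemma \ref{lem: noncritical}, we may start from a marked immersion $f$ near $\{\rho\le-t_0/3\}$. Using the marking to deform $\Theta$, we may assume $\Theta=\theta_f$ on this set. Put
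\[
A=\{\tau\le0,\ \rho\le-t_0/3\},\qquad B=\{\tau\le0,\ \rho\ge-t_0/2\}.
\]
By \eqref{tau}, $B$ is the disc $\{|\zeta|^2\le t_0/2\}$ in $\R^k$, and $C=A\cap B$ is the annulus $\{t_0/3\le|\zeta|^2\le t_0/2\}$. Both are polynomially convex in the chart. Also $A\cup B=\{\tau\le0\}$ and $A$ are Stein compacts, so $(A,B)$ is a Cartan pair.

Let $g=(\phi,0,0)$. Since $B$ is contractible and the manifold of Lagrangian frames is connected, there is a homotopy $\Theta_t$ over $B$ from $\Theta$ to $\theta_g$. Lemma \ref{lem: annulus} realizes its restriction to $C$ by a regular homotopy $c_t$. Lemma \ref{lem: gluing} then gives $F$ near $A\cup B$ and the homotopy $F_t$ near $A$.

To mark $F$, consider over $B$ the path $\Theta_t$ followed by a graphical path from $\theta_g$ to $\theta_F$. By Lemma \ref{lem: gluing}(1) and the contractibility of the graphical frames, its restriction to $C$ is homotopic to $\theta_{F_t}$ with fixed ends. By the homotopy extension property of $(B,C)$, we can make the two paths agree over $C$. Together they mark $F$ over $\{\tau\le0\}$, compatibly with $F_t$.

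The immersion and its marking extend to $\{\tau\le\epsilon\}$ for some small $\epsilon>0$. Lemma \ref{lem: noncritical} applied to $\tau$ takes us to $\{\tau\le2c\}$, which contains $\{\rho\le c\}$. All the homotopies used are defined near $\{\rho\le-c\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: oka}]
We allow $K=\emptyset$. Choose $\rho$ as above and regular values $t_1<t_2<\dots\to\infty$. Put $K_j=\{\rho\le t_j\}$. Since $K$ is $\holo(X)$-convex, we can arrange that $K\subset K_1$ and that $K_1$ lies in the open set where $\Theta=\theta_f$. Let $f_1$ be $f$ with the constant marking, perturbed by Lemma \ref{lem: injective} to be injective on $K_1$.

Suppose that a marked immersion $f_j$ near $K_j$ is given. Proposition \ref{prop: extension} gives a marked immersion $G$ on a Stein neighborhood $U$ of $K_{j+1}$, and a regular homotopy near $K_j$ from $G$ to $f_j$ which respects the markings. Approximate this homotopy by one on $U$, using Theorem \ref{thm: runge}. Then apply Lemma \ref{lem: injective} to its endpoint.

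We obtain a marked immersion $f_{j+1}$ near $K_{j+1}$, injective on $K_{j+1}$ and arbitrarily close to $f_j$ near $K_j$. Since the whole homotopy was approximated, the marking of $f_{j+1}$ over $K_j$ is that of $f_j$ followed by a short path.

If the errors decrease fast enough, the $f_j$ converge locally uniformly to a holomorphic map $F$ on $X$ with $F^*\alpha=0$. It is so close to $f_j$ near $K_j$ that it is an injective immersion on $K_j$, for every $j$, and it approximates $f$ on $K$. It inherits compatible markings over all the $K_j$. By the homotopy extension property these can be represented by homotopies extending one another. Their union is a homotopy on $X$ from $\Theta$ to $\theta_F$.
\end{proof}

\section{Examples}\label{sec: examples}

\begin{proof}[Proof of Theorem \ref{thm: existence}]
Projection to $\C^{2n}$ shows that (1) implies (2). Given (2), the tangent planes and their Hermitian complements split the trivial symplectic bundle into two Lagrangian subbundles. The first is $TX$, and $\omega$ identifies the second with $T^*X$. This gives (3). A trivialization as in (3) restricts on $TX$ to a formal Legendrian immersion, so (1) follows from Theorem \ref{thm: oka}.

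Condition (3) is clear if $TX$ is trivial. In general, $X$ has the homotopy type of a CW complex of dimension at most $n$, and the classifying space of $\mathrm{Sp}(2n,\C)$ is $3$-connected. So (3) holds for $n\le3$. For $n=4$ the only obstruction is the class $c_2(TX\oplus T^*X)=2c_2(X)-c_1(X)^2$.
\end{proof}

\subsection{Convex sets}
Let $K\subset\C^n$ be compact and convex. A formal Legendrian immersion near $K$ extends to $\C^n$ after shrinking the neighborhood. So every Legendrian immersion near $K$ is a uniform limit on $K$ of injective Legendrian immersions $\C^n\to\C^{2n+1}$. Since a Lagrangian immersion near $K$ has a Legendrian lift, the Runge theorem also holds for Lagrangian immersions of convex sets.

\subsection{Affine varieties}
Let $X$ be the complement of a smooth conic in $\mathbb P^2$. Then $H^2(X,\mathbb Z)=\mathbb Z/2$ is generated by the hyperplane class, and $c_1(X)$ is three times this class, hence nonzero. So $X$ has no holomorphic immersion into $\C^2$. By Theorem \ref{thm: existence} it has a holomorphic Lagrangian immersion into $\C^4$.

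The bound $n\le3$ is sharp. Let $X$ be the affine fourfold of pairs consisting of a point and a line in $\mathbb P^2$ which are not incident. The map $p\mapsto(p,p^\perp)$ is a homotopy equivalence $\mathbb P^2\to X$, and it pulls $TX$ back to $T\mathbb P^2\oplus\overline{T\mathbb P^2}$. Hence $c_1(X)=0$, while $c_2(X)$ is $-3$ times a generator of $H^4(X,\mathbb Z)=\mathbb Z$. So $X$ has no holomorphic Lagrangian immersion into $\C^8$.

\begin{remark}
In Lemma \ref{lem: gluing} we have no control on the size of $F$ away from the overlap, and the immersions we obtain need not be proper. We do not know whether condition (3) of Theorem \ref{thm: existence} yields a proper Legendrian embedding when $n\ge2$.
\end{remark}

\end{document}
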